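\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem (A)}
\newtheorem*{thmB}{Theorem (B)}
\newtheorem*{thmC}{Theorem (C)}
\newtheorem*{thmD}{Theorem (D)}
\newtheorem*{corE}{Corollary}
\newtheorem*{conjone}{Conjecture (1)}
\newtheorem*{conjtwo}{Conjecture (2)}
\theoremstyle{definition}
\newtheorem{notations}[thm]{Notations}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\qi}[1]{\langle #1\rangle}

\begin{document}

\title[The density function of a quadric]{A closed formula for the Hilbert-Kunz density function of a quadric, and its monotonicity in the characteristic}
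\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hilbert-Kunz density function, smooth quadric, matrix factorization, B-spline}

\begin{abstract}
We compute the Hilbert-Kunz density function of a smooth quadric of Krull dimension $n+1\geq 4$ in every prime characteristic. It is a fixed piecewise polynomial plus a geometric series of dilates of one explicit spline, so its break points can accumulate only at $(n+2)/2$. We prove that its value at every point decreases with the characteristic, and we determine where the decrease is strict. This is a pointwise form of Yoshida's conjecture, which concerns the integral of the function. We also find the exact H\"older exponent, and show that the partial integrals bound from below the $h$-function of every formally unmixed singular local ring of the same dimension and characteristic.
\end{abstract}
\maketitle

\section{Introduction}

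Let $(A,\m)$ be a Noetherian local ring, or a standard graded ring, of dimension $d$ and prime characteristic $p$, and let $q$ run through the powers of $p$. The Hilbert-Kunz (HK) multiplicity of Monsky [Mo] is $e_{HK}(A)=\lim_q \ell(A/\m^{[q]})/q^d$. For graded $A$ with $d\ge2$, Trivedi [T1] showed that it is the integral of the continuous function
$$f_A(x)=\lim_{q\to\infty}\frac{\ell(A/\m^{[q]})_{\lfloor xq\rfloor}}{q^{d-1}},$$
called the HK density function.

Let $R_{p,n+1}$ be the homogeneous coordinate ring of a smooth quadric in $\mathbb P^{n+1}$ in characteristic $p$. For odd $p$ one may take the equation $x_0^2+\cdots+x_{n+1}^2$. Put $d=n+1$, write $f_p$ for the density function of $R_{p,d}$, and let
$$\sec z+\tan z=\sum_{r\geq0}m_rz^r.$$
Two conjectures have guided the study of these rings.

\begin{conjone}[Watanabe-Yoshida {[WY]}]
If $A$ is a formally unmixed nonregular local ring of dimension $d$ and characteristic $p>2$, then $e_{HK}(A)\geq e_{HK}(R_{p,d})\geq 1+m_d$.
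\end{conjone}

\begin{conjtwo}[Yoshida]
For fixed $d$, the number $e_{HK}(R_{p,d})$ decreases with $p$.
\end{conjtwo}

The first inequality of Conjecture~(1) was proved for complete intersections in [ES], [CR] and in small dimensions in [WY], [AE]. Gessel and Monsky [GM] showed that $e_{HK}(R_{p,d})\to1+m_d$ as $p\to\infty$.

Trivedi [T2] approached the conjectures through $f_p$. For odd $p>n-2$ she showed that $f_p\geq f_\infty:=\lim_pf_p$, and hence
$$1+m_d\leq e_{HK}(R_{p,d})\leq 1+m_d+(2n-4)/p.$$
For $p\geq 3n-4$ (half of this suffices for even $n$) she expressed $f_p$ by products of matrices, indexed by words in $n-2$ letters. That description holds outside a null set, which is uncountable when $n\geq4$. She deduced that for large $p$ the multiplicity is a strictly decreasing rational function of $p$.

For the multiplicity, the restrictions on $p$ have since been removed. Meng proved the lower bound [Me1] and Conjecture~(2) [Me2] for all odd $p$. Pak, Shapiro, Smirnov and Yoshida [PSSY] proved rationality for all odd $p$. Other proofs of Meng's theorems are in [K] and [PSSY], and $p=2$ is treated in [CR].

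In this paper we return to the density function, and obtain the corresponding statements for the function itself, with no restriction on $p$.

Let $B_k$ be the $k$-fold convolution of the indicator function of $[-\frac12,\frac12]$. Put
$$x_*=\frac{n+2}2,\qquad \kappa=\frac{n(p-1)}2,\qquad (1+t+\cdots+t^{p-1})^d=\sum_{a\in\Z} b_at^a .$$
We call the case where $p=2$ and $n$ is odd \emph{exceptional}. In every other case $\kappa$ is an integer, and for $i\in\Z$ we set
$$\mu_i=\sum_{l\in\Z}(-1)^lb_{\kappa+i+lp},\qquad c=\mu_0,\qquad \eta_{i+1/2}=\mu_i-(-1)^ic.$$
In the exceptional case we set $c=0$ and $\eta_j=2^{d/2}\sin(\pi j/2)$ for $j\in\Z$. Finally let
$$\rho=\rho_p=\frac c{p^n},\qquad H_p(u)=\frac2{p^n}\sum_{j>0}\eta_j\,B_d(|u|+j).$$
Only the indices $j<d/2$ contribute to $H_p$.

\begin{thmA}
For every $n\geq3$, every prime $p$ and every $y\in\R$,
$$f_p(x_*+y)=f_\infty(x_*+y)+\sum_{r\geq1}\rho^{\,r-1}H_p(p^ry),$$
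where
\begin{equation}\label{finf}
f_\infty(x_*+y)=2B_d(y+\tfrac12)-2\sum_{i\geq0}(-1)^iB_d(|y|+i+\tfrac12).
\end{equation}
\end{thmA}

The $\eta_j$ can have either sign, so the formula does not by itself compare two characteristics. That comparison is our main result.

\begin{thmB}
Let $n\geq3$ and let $p<p'$ be primes. Then
$$f_p(x)\geq f_{p'}(x)\geq f_\infty(x)\qquad\text{for every }x.$$
The first inequality is strict exactly when $|x-x_*|<\frac{n-2}{2p}$, or, in the exceptional case, exactly when $|x-x_*|<\frac{n-1}4$.
\end{thmB}

Integrating gives Conjecture~(2), and the proof gives more.

\begin{corE}
Let $n\geq 3$. Then $p\,(e_{HK}(R_{p,d})-1-m_d)$ is a positive and strictly decreasing function of the prime $p$. For odd $p$,
$$e_{HK}(R_{p,d})<1+m_d+\frac{12}{p^2}\Bigl(\frac23\Bigr)^{d}.$$
Neither the power of $p$ nor the base $2/3$ can be improved.
\end{corE}

The next theorem answers, for quadrics, Questions~1 and~2 of [T2] on smoothness and polynomial pieces. We write $C^\beta$ for the H\"older classes.

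\begin{thmC}
Let $n\geq3$.
\begin{enumerate}
\item Outside any neighbourhood of $x_*$, the function $f_p$ is $C^{n-1}$ and has finitely many polynomial pieces, with rational coefficients. The total number of pieces is finite if and only if $p=2$ and $n$ is odd or equal to $6$.
\item In the exceptional case $f_p\in C^{n-1}(\R)$. In all other cases $\alpha=n-\log_pc$ satisfies $1<\alpha<n-1$, and $f_p$ lies in $C^\beta(\R)$ for every $\beta<\alpha$ and for no $\beta>\alpha$.
\end{enumerate}
\end{thmC}

For $n=3$ this corrects a remark of [T2]; see Section~8. Other rings with non-smooth density function appear in [Me3].

The first inequality of Conjecture~(1) has no pointwise analogue (Remark~\ref{ver}), but it has one for all partial integrals. For $s>0$, Taylor [Ta] introduced
$$h_A(s)=\lim_{q\to\infty}q^{-d}\,\ell\bigl(A/(\m^{\lceil sq\rceil}+\m^{[q]})\bigr).$$
This equals $\int_0^sf_A$ in the graded case, and equals $e_{HK}(A)$ for large $s$.

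\begin{thmD}
Let $A$ be a formally unmixed nonregular local ring of dimension $d=n+1\geq 4$ and characteristic $p$. Then for every $s>0$
$$h_A(s)\geq\int_0^sf_p(x)\,dx\geq\int_0^sf_\infty(x)\,dx.$$
\end{thmD}

The first inequality answers Question~4.1 of Miller and Taylor [MT], who treated complete intersections and Cohen-Macaulay rings of dimension at most three; see also [LQY].

We now describe the method. Like Langer [L], Achinger [A] and Trivedi, we split $F^e_*R$ into free and spinor summands. We show that one polynomial records all the multiplicities, and that it satisfies a scalar recursion. This is a graded refinement of the recursion for the HK function in [HM] and [Me2], and it gives Theorem~(A). For Theorem~(B) we write $H_p$ as a sum of convolutions of B-splines with kernels supported in $[-\frac12,\frac12]$, and prove that each kernel decreases with $p$. Here we evaluate trigonometric sums by residues, as Meng [Me2] does for the multiplicity. Theorem~(D) is reduced to hypersurfaces, where the semicontinuity argument of [ES] and [MT] applies.

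\begin{notations}
Throughout, $n\geq3$, $S=\Bbbk[x_0,\dots,x_{n+1}]$ and $R=R_{p,d}=S/(Q)$. Lengths do not change under field extension, so we take $\Bbbk$ algebraically closed and
\begin{equation}\label{nf}
Q=\begin{cases}x_0x_1+\cdots+x_nx_{n+1}& n\text{ even},\\ x_0^2+x_1x_2+\cdots+x_nx_{n+1}& n\text{ odd}.\end{cases}
\end{equation}
We write $\qi q=1+t+\cdots+t^{q-1}$ and $x_+=\max(x,0)$. The symbol $\Hilb$ denotes the Hilbert series, and $[t^a]$ the coefficient of $t^a$. We extend $f_p$ by zero to $x<0$. We take \eqref{finf} as the definition of $f_\infty$, and check in Section~4 that it is the limit of the $f_p$.
\end{notations}

\section{Preliminaries}

\begin{thm}[{[T1, Theorem 1.1]}]\label{unif}
The functions $q^{-n}\ell(R/\m^{[q]})_{\lfloor xq\rfloor}$ converge uniformly to $f_p$. The limit is continuous and compactly supported, and its integral is $e_{HK}(R)$.
\end{thm}

A \emph{linear module} with $r$ generators is the cokernel of $\phi\colon S(-1)^r\to S^r$, where $\phi,\psi$ are matrices of linear forms with $\phi\psi=\psi\phi=Q\cdot\mathrm{id}$. Its Hilbert series is $r/(1-t)^d$.

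\begin{thm}[{[BEH]}]\label{beh}
In every characteristic, nonzero linear modules exist, and every graded maximal Cohen-Macaulay $R$-module is a direct sum of shifts of $R$ and of linear modules.
\end{thm}

For $k\geq2$ the spline $B_k$ is even, of class $C^{k-2}$, and positive exactly on $(-\frac k2,\frac k2)$. It is given by (see [S])
\begin{equation}\label{bs}
B_k(x)=\frac1{(k-1)!}\sum_{i=0}^k(-1)^i\binom ki\Bigl(\frac k2-i-x\Bigr)_+^{k-1}.
\end{equation}

\begin{lemma}\label{taylor}
We have $m_{r-2}\leq3m_r$ for $r\geq2$. The functions $a/\sin a$ and $\sin(va)/\sin a$, where $0<v\leq1$, have nonnegative Taylor coefficients.
\end{lemma}

\begin{proof}
Below, $l$ runs through the odd positive integers. For even $r$, the product $\sec z=\prod_l(1-4z^2/\pi^2l^2)^{-1}$ gives $m_r\geq(4/\pi^2)m_{r-2}$. For odd $r$ we have $m_r=2\sum_l(2/\pi l)^{r+1}$, so Cauchy-Schwarz gives $m_r/m_{r-2}\geq m_3/m_1=1/3$. For the second assertion, exponentiate
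$$\log\frac{\sin va}{v\sin a}=\sum_{i\geq1}\frac{\zeta(2i)}{i\pi^{2i}}(1-v^{2i})a^{2i}$$
and its limit as $v\to0$.
\end{proof}

For the rest of this section assume that $n(p-1)$ is even. The definition of $\mu_i$ and the symmetry of the $b_a$ give $\mu_{i+p}=-\mu_i$ and $\mu_{p-1-i}=\mu_i$. Hence $\eta_{-j}=-\eta_j$ and $\eta_{1/2}=0$. Put $a_l=(2l-1)\pi/2p$ and
$$L_p(\Theta)=\frac1{p^{n+1}}\sum_{l=1}^p\Bigl(\frac{\sin pa_l}{\sin a_l}\Bigr)^n\Theta(a_l).$$
For $j\in\Z+\frac12$ let $D_j(a)=\sin(2ja)/\sin a$. This is a polynomial in $\sin^2a$ of degree $|j|-\frac12$.

\begin{lemma}\label{res}
Let $p$ be any positive integer with $n(p-1)$ even, and let $\tau=1/p$.
\begin{enumerate}
\item $p^{-n}\mu_{j-1/2}=L_p(D_j)$. Hence $\rho=L_p(1)$ and $p^{-n}\eta_j=L_p\bigl(D_j-D_j(\frac\pi2)\bigr)$.
\item If $\Theta$ is a polynomial in $\sin^2a$ of degree less than $n/2$, then
$$L_p(\Theta)=\tau\,[z^{n-1}]\,(\sec z+\tan z)\Bigl(\frac{\tau z}{\sin\tau z}\Bigr)^n\Theta(\tau z).$$
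\end{enumerate}
\end{lemma}

\begin{proof}
(1) The number $\mu_i$ is the average of $t^{-\kappa-i}\qi p^d$ over the roots $t=\exp(2\sqrt{-1}\,a_l)$ of $t^p=-1$. At $a=a_l$ the real part of this quantity is
$$\Bigl(\frac{\sin pa}{\sin a}\Bigr)^d\cos\bigl(pa-(2i+1)a\bigr)=\Bigl(\frac{\sin pa}{\sin a}\Bigr)^nD_{i+1/2}(a),$$
because $\cos pa=0$ and $\sin^2pa=1$.

(2) Let $T=\tan$ for even $n$ and $T=\sec$ for odd $n$. The function $T(pa)\Theta(a)/\sin^na$ has period $\pi$ and tends to $0$ as $|\mathrm{Im}\,a|\to\infty$. So its residues at $0,a_1,\dots,a_p$ sum to zero. The residue of $T(pa)$ at $a_l$ is $-(\sin pa_l)^n/p$. Therefore
$$p^nL_p(\Theta)=[a^{n-1}]\,T(pa)(a/\sin a)^n\Theta(a).$$
By parity we may replace $T$ by $\sec+\tan$. Now substitute $a=\tau z$.
\end{proof}

Let $U_r(\tau)=[z^r](\sec z+\tan z)(\tau z/\sin\tau z)^{r+1}$. For $r\geq2$ this is a nonconstant polynomial in $\tau^2$ with nonnegative coefficients and constant term $m_r$. The case $p=1$ of the lemma gives $U_r(1)=1$. Since $\rho_p=\tau U_{n-1}(\tau)$, we obtain, outside the exceptional case,
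\begin{equation}\label{rho}
m_{n-1}/p<\rho_p<1/p,\qquad\text{and $\rho_p$ decreases with $p$.}
\end{equation}

\section{Formula for the Hilbert series of $R/\m^{[q]}$}

Define polynomials $M$, $N$ and $C$ by
$$M=t^\kappa\sum_{i=0}^{p-1}\mu_it^i,\qquad \qi p^d=(1+t^p)N+M,\qquad C=N+M=\qi p^d-t^pN.$$
In the exceptional case we take $M=(2t)^{d/2}$ instead. In all cases $t^{d(p-1)}M(1/t)=M(t)$, and so
\begin{equation}\label{symN}
t^{n(p-1)-1}N(1/t)=N(t).
\end{equation}

A finite dimensional graded vector space with an operator of positive degree is a direct sum of graded Jordan blocks, which we call \emph{strings}. The \emph{centre} of a string is the average of its lowest and highest degrees. A space with an operator $T$ of degree $2$ is \emph{balanced at} $\Delta$ if $T^p=0$ and all strings of length less than $p$ have centre $\Delta$. The proof of the next lemma is a graded form of the multiplication rule in [HM].

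\begin{lemma}\label{bal}
Outside the exceptional case, $V=S/\m^{[p]}$ with the operator $T=Q$ is balanced at $\Delta=\kappa+p-1$.
\end{lemma}

\begin{proof}
We first show that a tensor product of balanced spaces, with the operator $T\otimes1+1\otimes T$, is balanced at the sum of the centres. A tensor product with a free $\Bbbk[T]/(T^p)$-module is free. Let $V_a$ be the string of length $a$ and centre $0$. For $1\leq a<p$ we have $V_2\otimes V_a\cong V_{a+1}\oplus V_{a-1}$. Indeed, $\Bbbk[x,y]/(x^2,y^a)$ is generated by $1$ and $x$ over $\Bbbk[x+y]$, and $(x+y)^a=axy^{a-1}\neq0$. Thus tensoring with $V_2$ preserves balanced spaces. Since $V_a$ is a summand of $V_2^{\otimes(a-1)}$ for $a\le p$, the claim follows from the Krull-Schmidt theorem.

The monomial bases show that $\Bbbk[x,y]/(x^p,y^p)$ with $T=xy$ is balanced at $p-1$, and that for odd $p$ the space $\Bbbk[x]/(x^p)$ with $T=x^2$ is balanced at $(p-1)/2$. By \eqref{nf}, $V$ is balanced at $(n+2)(p-1)/2=\Delta$.
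\end{proof}

For odd $p$ the following lemma is closely related to Langer's description of the first Frobenius push-forwards [L].

\begin{lemma}\label{first}
Exclude the exceptional case. If $X$ is a linear module with $r$ generators, then $\Hilb(X/\m^{[p]}X)=rC$. Moreover $\Hilb(R/\m^{[p]})=(1+t)C-ct^{\kappa+p}$.
\end{lemma}

\begin{proof}
Let $(\phi,\psi)$ define $X$. Let $\Phi$ be the operator of degree one on $V^r$ that acts as $\phi$ in even degrees and as $\psi$ in odd degrees. Then $\Phi^2=T$, and a $\Phi$-string of length $l$ splits into $T$-strings of lengths $\lceil l/2\rceil$ and $\lfloor l/2\rfloor$. So $l\leq2p$.

If $l<2p$ were even, we would get two $T$-strings of length less than $p$ with different centres, contrary to Lemma~\ref{bal}. If $l$ is odd, one of the $T$-strings has length in $[1,p-1]$ and has the same centre as the $\Phi$-string. Hence all $\Phi$-strings of length less than $2p$ have centre $\Delta$. Call these strings short.

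Let $\beta(t)$ count the lowest degrees of the strings of length $2p$, and let $\gamma(t)$ be the Hilbert series of the sum of the short strings. Then
$$\qi{2p}\beta+\gamma=r\qi p^{d+1}=\qi{2p}\,rN+r\qi pM.$$
Both $\gamma$ and $\qi pM$ are supported in the $2p-1$ degrees from $\Delta-p+1$ to $\Delta+p-1$. No nonzero multiple of $\qi{2p}$ has such support. Therefore $\beta=rN$ and $(1-t)\gamma=r(1-t^p)M$.

The terms of degree at most $\Delta$ in $(1-t)\gamma$ count the lowest degrees of the short strings, and they add up to $rM$. Consequently $\Hilb(\operatorname{coker}\Phi)=rC$, and there are $r\mu_{p-1}=rc$ strings of length one.

In odd degrees $\operatorname{coker}\Phi$ is $X/\m^{[p]}X$. Exchanging $\phi$ and $\psi$ in the definition of $\Phi$ deals with the even degrees. Finally, $\operatorname{coker}\Phi^2=(R/\m^{[p]})^r$ has Hilbert series $(1+t)rC-rct^{\Delta+1}$.
\end{proof}

\begin{prop}\label{rec}
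Define $P_q$ by
\begin{equation}\label{defP}
\Hilb(R/\m^{[q]})=(1+t)\qi q^d-t^qP_q .
\end{equation}
Then $P_1=1$, and in all cases
\begin{equation}\label{recP}
P_{pq}=(1+t)\qi q^dN(t^q)+c\,t^{q\kappa}P_q .
\end{equation}
Moreover $t^{n(q-1)}P_q(1/t)=P_q(t)$.
\end{prop}

\begin{proof}
Since $C=\qi p^d-t^pN$, the recursion is equivalent to
\begin{equation}\label{recH}
\Hilb(R/\m^{[pq]})=(1+t)\qi q^dC(t^q)-c\,t^{q(\kappa+p)}P_q.
\end{equation}

Suppose first that we are not in the exceptional case, and let $q=p^e$. Apply Theorem~\ref{beh} to the summands $\bigoplus_iR_{a+iq}$, $0\leq a<q$, of $F^e_*R$. Let $P(t)$ count the generators of the free summands and $E(t)$ those of the linear summands, both by their degree in $R$. Comparing Hilbert series gives
$$(1+t)\qi q^d=(1+t^q)P+E.$$
Tensoring $F^e_*R$ with $R/\m$ gives $\Hilb(R/\m^{[q]})=P+E$, as in [A]. Hence $P=P_q$. Tensoring with $R/\m^{[p]}$ and using Lemma~\ref{first} gives
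$$\Hilb(R/\m^{[pq]})=P\bigl((1+t^q)C(t^q)-ct^{q(\kappa+p)}\bigr)+E\,C(t^q),$$
which is \eqref{recH}.

In the exceptional case write $Q=x_0^2+Q'$ and $S'=\Bbbk[x_1,\dots,x_d]$, and let $\mathfrak a=(x_1^2,\dots,x_d^2,Q')$. Under $T=xy$, the space $\Bbbk[x,y]/(x^2,y^2)$ is the sum of one free string and two strings of length one in degree $1$. So the nonfree strings of $Q'$ on $S'/(x_1^2,\dots,x_d^2)$ have length one and are counted by $(2t)^{d/2}=M$. Hence $\Hilb(S'/\mathfrak a)=C$.

The ring $R$ is free over $S'$ on $1$ and $x_0$, and $\m^{[2q]}=\mathfrak a^{[q]}R$. Flatness of Frobenius on $S'$ gives $\Hilb(S'/\mathfrak a^{[q]})=\qi q^dC(t^q)$. This is \eqref{recH} with $c=0$.

The symmetry of $P_q$ follows by induction from \eqref{symN} and \eqref{recP}.
\end{proof}

\section{The HK density functions $f_p$ and $f_\infty$}

Put $g_p(y)=f_p(x_*+y)-f_\infty(x_*+y)$.

\begin{proof}[Proof of Theorem (A)]
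Say that a family of power series $X_q$ has \emph{profile} $\varphi$ if $q^{-n}[t^{a_q}]X_q\to\varphi(x)$ whenever $a_q/q\to x$. Expanding $(1-t^q)^d/(1-t)^d$ and using \eqref{bs} shows that $(1+t)\qi q^d$ has profile $2B_d(x-d/2)$. By Theorem~\ref{unif} and \eqref{defP}, the family $P_q$ has a profile, whose value at $n/2+y$ is
\begin{equation}\label{nu}
\nu(y)=2B_d(y+\tfrac12)-f_p(x_*+y).
\end{equation}
The symmetry of $P_q$ shows that $\nu$ is even. Hence so is
$$g_p(y)=2\sum_{i\geq0}(-1)^iB_d(|y|+i+\tfrac12)-\nu(y).$$
For $y\leq0$, the right side is the value at $n/2+y$ of the profile of the power series
$$G_q=\frac{(1+t)\qi q^d}{1+t^q}-P_q.$$
By \eqref{recP} we have $G_{pq}=(1+t)\qi q^d\Lambda(t^q)+ct^{q\kappa}G_q$, where
$$\Lambda=\frac{M}{1+t^p}-\frac{ct^\kappa}{1+t}=\sum_{j>0}\eta_j\,t^{\kappa+j-1/2}.$$
Take the coefficient of degree $\lfloor pq(n/2+y)\rfloor$, divide by $(pq)^n$ and let $q\to\infty$. For $y\leq0$ this gives
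$$g_p(y)=\frac2{p^n}\sum_{j>0}\eta_jB_d(py-j)+\rho\,g_p(py)=H_p(py)+\rho\,g_p(py).$$
By evenness the outer equality holds for all $y$. Since $g_p$ is bounded and $0\leq\rho<1$, iterating it proves the formula.
\end{proof}

By Lemma~\ref{res}, $p^{-n}\eta_j=O(1/p)$ for $0<j<d/2$. Hence $f_p\to f_\infty$ uniformly. We also record what \eqref{recP} gives directly on taking profiles:
\begin{equation}\label{nurec}
\nu(y)=\sum_{r\geq0}\rho^r\omega(p^ry),
\end{equation}
where $\omega$ is a finite linear combination of translates of $y\mapsto B_d(py)$.

\section{Comparison of two characteristics}

\subsection{Decomposition of $H_p$}
For $k\geq1$ define
$$F_k(u)=\frac2{p^n}\sum_j\eta_jB_k(u-j),\qquad K_k(u)=\int_0^{(1/2-|u|)_+}F_k(x)\,dx,$$
where $j$ now takes both signs. Then $F_k$ is odd and $F_{k+1}=B_1*F_k$. We add a superscript $(p)$ when $p$ varies.

\begin{lemma}\label{tel}
We have $H_p=\sum_{k=1}^nB_{n-k}*K_k$, where convolution with $B_0$ is the identity.
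\end{lemma}

\begin{proof}
Let $F_k^+$ equal $F_k$ on $(0,\infty)$ and $0$ elsewhere. Since $F_k$ is odd, $B_1*F_k^+=F_{k+1}^++K_k$. Iterating, we get
$$B_n*F_1^+-F_d^+=\sum_{k=1}^nB_{n-k}*K_k.$$
Almost everywhere, $F_1^+$ is the part of the sum defining $F_1$ with $j>0$. So $B_n*F_1^+(u)=2p^{-n}\sum_{j>0}\eta_jB_d(u-j)$. For $u<0$ this is $H_p(u)$. For $u>0$, subtracting $F_d(u)$ leaves $-2p^{-n}\sum_{j<0}\eta_jB_d(u-j)=H_p(u)$.
\end{proof}

Thus only the values of $F_k$ on $(0,\frac12)$ matter. There $F_1=0$. Also $F_2=0$ there, except in the exceptional case, where $F_2(u)=2^{(3-n)/2}u>0$.

From now on fix $3\leq k\leq n$ and $0<u\leq\frac12$, and put
$$v=2u,\qquad\Theta_k(a)=\sum_{j\in\Z+1/2}D_j(a)B_k(u-j),\qquad\epsilon=\Theta_k(\pi/2).$$
Only the indices with $|j|<(k+1)/2$ occur, so $\Theta_k$ is a polynomial in $\sin^2a$ of degree less than $k/2$. Outside the exceptional case, Lemma~\ref{res} gives
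\begin{equation}\label{FL}
F_k(u)=2L_p(\Theta_k-\epsilon).
\end{equation}
For $k=3,4$ only $j=\pm\frac32$ contribute to $F_k(u)$, and $D_{3/2}-D_{3/2}(\frac\pi2)=4\cos^2a$. So by \eqref{bs}
\begin{equation}\label{small}
F_k(u)=8L_p(\cos^2a)\,w_k(u),\qquad w_3=\frac{u^2}2,\quad w_4=\frac u4+\frac{u^3}3 .
\end{equation}
For all $k\geq 3$, Poisson summation gives the classical expansion (compare [S])
\begin{equation}\label{poi}
\Theta_k(a)=\sin^{k-1}a\,\sum_{l\in\Z}(-1)^{l(k+1)}\frac{\sin\bigl(v(a+\pi l)\bigr)}{(a+\pi l)^k}.
\end{equation}

\begin{lemma}\label{pos}
The function $(a/\sin a)^k\Theta_k(a)$ has nonnegative Taylor coefficients and constant term $v$. If $k\geq5$, then $0\leq\epsilon\leq2.03\,(2/\pi)^{k-1}v$.
\end{lemma}

\begin{proof}
We use that $|\sin l\theta|\leq l\sin\theta$ for $0\leq\theta\leq\pi$ and integers $l\geq1$.

Let $X=\Theta_k/\sin^ka$. By \eqref{poi}, the polar part of $X$ at $0$ is that of
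$$a^{-k}\,\frac{\sin va}{\sin a}+\frac\gamma a,$$
where $\gamma=0$ for even $k$, and $\gamma=2\sum_{l\geq1}\sin(\pi lv)/(\pi l)^k$ for odd $k$. We have $\gamma\geq0$, because $\sum_{l\geq2}l^{1-k}<1$. By Lemma~\ref{taylor} the polar part has nonnegative coefficients, and its leading term is $va^{-k}$.

Now $X$ lies in the span of the functions $\csc^ia$ with $1\leq i\leq k$ and $i\equiv k\pmod 2$. Another basis of this span consists of derivatives of even order of $\csc a$ (for odd $k$) or of $\csc^2a$ (for even $k$). Each such derivative has nonnegative Laurent coefficients, and its polar part is a single power of $a$. So $X$ is a nonnegative combination of them. This proves the first assertion.

By \eqref{poi},
$$\epsilon=2\Bigl(\frac2\pi\Bigr)^k\sum_{l\geq0}(-1)^{l(k+1)}\frac{\sin((2l+1)\pi v/2)}{(2l+1)^k}.$$
The first term dominates the sum of the others, so $\epsilon\geq0$. The upper bound follows from $|\sin\theta|\leq|\theta|$ and $\sum_{l\geq0}(2l+1)^{-4}=\pi^4/96<1.015$.
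\end{proof}

\subsection{Odd characteristics}

\begin{lemma}\label{crit}
Let $\Theta$ be as in Lemma~\ref{res}(2), and let $k\le n$. Suppose that $(a/\sin a)^k\Theta=W^+-W^-$, where $W^\pm$ are even power series with nonnegative coefficients. Suppose also that the derivative of $aW^-(a)$ at $1/\sqrt3$ is less than $W^+(0)$. Then $L_p(\Theta)$ is positive and strictly decreasing for odd $p\geq3$, and $pL_p(\Theta)$ has a positive limit.
\end{lemma}

\begin{proof}
Write $W^\pm=\sum_iW_i^\pm a^{2i}$. For $r\geq0$ put
$$\varphi_r(\tau)=\tau[z^r](\sec z+\tan z)\,(W^+-W^-)(\tau z).$$
Since $m_{r-2i}\leq3^im_r$, for $0\leq\tau\leq\frac13$ we have
$$\varphi_r'(\tau)=\sum_{2i\leq r}(2i+1)m_{r-2i}(W_i^+-W_i^-)\tau^{2i}\geq m_r\Bigl(W_0^+-\sum_i(2i+1)W_i^-3^{-i}\Bigr)>0.$$
Also $\varphi_r(0)=0$. Write $(a/\sin a)^{n-k}=\sum\beta_ia^{2i}$, so that $\beta_0=1$ and $\beta_i\geq0$. Lemma~\ref{res} gives $L_p(\Theta)=\sum_{2i<n}\beta_i\tau^{2i}\varphi_{n-1-2i}(\tau)$ at $\tau=1/p$, and the assertions follow.
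\end{proof}

\begin{prop}\label{odd}
For odd primes $p$, the number $F_k^{(p)}(u)$ is positive and strictly decreasing in $p$, and $pF_k^{(p)}(u)$ has a positive limit.
\end{prop}

\begin{proof}
At $a=1/\sqrt3$ we have $a/\sin a<1.06$ and $1-a\cot a<0.12$.

For $k=3,4$ it suffices by \eqref{small} to treat $\Theta=\cos^2a$. We have
$$(a/\sin a)^3\cos^2a=\tfrac12a^3\csc''a-\tfrac12a^3\csc a=:W^+-W^-.$$
Here $W^+(0)=1$, while at $1/\sqrt3$
$$(aW^-)'=\frac{a^3}{2\sin a}(4-a\cot a)<\frac{1.06\cdot3.12}6<1.$$
So Lemma~\ref{crit} applies.

For $k\geq5$ use \eqref{FL}, with $W^+=(a/\sin a)^k\Theta_k$ and $W^-=\epsilon(a/\sin a)^k$. By Lemma~\ref{pos} both have nonnegative coefficients, and $W^+(0)=v$. At $1/\sqrt3$,
$$(aW^-)'=\epsilon\Bigl(\frac a{\sin a}\Bigr)^k\bigl(1+k(1-a\cot a)\bigr)\leq2.03\,(0.64)^{k-1}(1.06)^k(1+0.12k)\,v.$$
The coefficient of $v$ is less than $0.74$ for $k=5$, and it decreases with $k$. So Lemma~\ref{crit} applies again.
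\end{proof}

\subsection{Characteristic two}

\begin{prop}\label{two}
We have $F_k^{(2)}(u)>F_k^{(3)}(u)$ if $n$ is even, and $F_k^{(2)}(u)>\frac54F_k^{(3)}(u)$ if $n$ is odd.
\end{prop}

\begin{proof}
For a polynomial $\Theta$ in $\sin^2a$, the definition of $L_p$ gives
\begin{equation}\label{L3}
L_3(\Theta)=(\tfrac23)^{n+1}\Theta(\tfrac\pi6)+(-1)^n3^{-n-1}\Theta(\tfrac\pi2),
\end{equation}
and $L_2(\Theta)=2^{-n/2}\Theta(\frac\pi4)$ for even $n$.

Let $k=3$ or $4$. Then $F_k^{(3)}=4(\frac23)^nw_k\leq\frac43(\frac23)^nu$. For even $n$ we have $F_k^{(2)}=4\cdot2^{-n/2}w_k$. For odd $n$ we have
$$F_k^{(2)}=2^{(3-n)/2}\bigl(B_k(u-1)-B_k(u+1)\bigr)>2.5\cdot2^{-n/2}u,$$
since the bracket equals $u$ or $u-u^3/3$. As $2^{-1/2}>\frac23$, both assertions follow.

Let $k\geq5$, and put $\chi_n=\frac23(2\sqrt2/3)^n$. Then
$$F_k^{(3)}=2^{1-n/2}\chi_n\bigl(\Theta_k(\tfrac\pi6)-\epsilon\bigr),\qquad
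F_k^{(2)}=2^{1-n/2}\cdot\begin{cases}\Theta_k(\frac\pi4)-\epsilon&n\text{ even},\\ \Theta^*&n\text{ odd}.\end{cases}$$
Here $\Theta^*$ is the right side of \eqref{poi} at $a=\pi/4$, with $(-1)^{lk}$ in place of $(-1)^{l(k+1)}$. It comes from Poisson summation over $\Z$ instead of $\Z+\frac12$.

Put $w=(2\sqrt2/\pi)^{k-1}v$. At $a=\pi/4$ the term $l=0$ is at least $(2\sqrt2/\pi)w>0.9w$. The other terms total at most $w\sum_{l\neq0}(1+4l)^{-4}<0.015w$ in absolute value. Hence
$$\Theta_k(\tfrac\pi4)>0.885\,w,\qquad\Theta^*>0.885\,w.$$
Similarly $\Theta_k(\frac\pi6)\leq(3/\pi)^{k-1}v\sum_l(1+6l)^{-4}<1.003\,(3/\pi)^{k-1}v$. Therefore
$$\chi_n\Theta_k(\tfrac\pi6)<0.631\,w,\qquad\text{and}\qquad\chi_n\Theta_k(\tfrac\pi6)<0.595\,w\ \text{ if }k<n.$$
Since $\epsilon\geq0$ and $\frac54\cdot0.631<0.885$, the case of odd $n$ is done.

For even $n$ it suffices to show that $\chi_n\Theta_k(\frac\pi6)+(1-\chi_n)\epsilon<0.885w$. Proposition~\ref{odd} gives $\Theta_k(\frac\pi6)>\epsilon$, so the left side decreases with $n$. We may therefore assume that $n\in\{k,k+1\}$. Now use $\epsilon\leq2.03\cdot2^{(1-k)/2}w$, together with $1-\chi_6<0.532$ for $k=5,6$ and $1-\chi_n<1$ for $k\geq 7$. The left side is then less than $(0.595+0.28)w$ for odd $k$, and less than $(0.631+0.2)w$ for even $k$.
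\end{proof}

\begin{proof}[Proof of Theorem (B)]
By Propositions~\ref{odd} and~\ref{two}, each $K_k$ is even, nonnegative, and nonincreasing on $[0,\infty)$. Convolution with $B_1$ preserves these properties, so $H_p$ has them by Lemma~\ref{tel}. In particular $g_p\geq0$.

Suppose that $(p,n)$ is not exceptional. The same results give
$$H_p-H_{p'}\geq B_{n-3}*\bigl(K_3^{(p)}-K_3^{(p')}\bigr)\geq0,$$
and the middle term is positive for $|u|<\frac{n-2}2$. Using \eqref{rho}, we obtain for every $r\geq1$
$$\rho_p^{r-1}H_p(p^ry)\geq\rho_{p'}^{r-1}H_{p'}(p^ry)\geq\rho_{p'}^{r-1}H_{p'}\bigl((p')^ry\bigr).$$
For $r=1$ and $|y|<\frac{n-2}{2p}$ the first inequality is strict. For $|y|\geq\frac{n-2}{2p}$ all terms vanish, because $\eta_{1/2}=0$. Now sum over $r$.

In the exceptional case it is enough to take $p'=3$. We have
$$H_2-\tfrac54H_3\geq B_{n-2}*K_2^{(2)}\ge 0.$$
The middle term is positive for $|u|<\frac{n-1}2$, and $H_2$ vanishes elsewhere. By \eqref{L3}, $\rho_3<(\frac23)^4<\frac15$. Hence
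$$g_3(y)\leq\frac{H_3(2y)}{1-\rho_3}\leq\tfrac54H_3(2y)\leq H_2(2y)=g_2(y),$$
and the last inequality is strict for $|y|<\frac{n-1}4$.
\end{proof}

\section{Applications}

\subsection{The HK multiplicity}

\begin{proof}[Proof of the Corollary]
By [GM] and the uniform convergence of $f_p$, we have $\int f_\infty=1+m_d$. So Theorem~(A) gives
$$p\,\bigl(e_{HK}(R)-1-m_d\bigr)=\frac1{1-\rho_p/p}\int_\R H_p .$$
The inequalities in the proof of Theorem~(B) show that this is positive and strictly decreasing. By Proposition~\ref{odd}, Lemma~\ref{tel} and Fatou's lemma, $\liminf_p p\int H_p>0$. Thus the power $p^{-2}$ cannot be improved.

Let $p$ be odd and $\tau=1/p$. Setting $t=1$ in \eqref{defP} and \eqref{recP} and letting $q\to\infty$ gives $2-e_{HK}(R)=(p^d-M(1))/(p^d-c)$. We have $\sum_{0<j<p}D_j(a)=\sin^2(pa)/\sin^2a$. So Lemma~\ref{res}, with part (2) applied to $n+2$, gives $M(1)=p^dU_d(\tau)$. We recover Meng's formula [Me2]
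$$e_{HK}(R)-1=\frac{U_d(\tau)-\tau^2U_{d-2}(\tau)}{1-\tau^2U_{d-2}(\tau)}.$$
As $U_d(\tau)\leq1$, the right side is at most $U_d(\tau)$. Since $U_d$ is a polynomial in $\tau^2$ with nonnegative coefficients,
$$U_d(\tau)-m_d\leq9\tau^2\bigl(U_d(\tfrac13)-m_d\bigr).$$
By \eqref{L3} for $n+2$ we have $U_d(\frac13)=\frac43(\frac23)^d-(-1)^d3^{-d-1}$, and Lemma~\ref{taylor} gives $m_d>3^{-d-1}$. This proves the upper bound.

For $p=3$ the formula shows that $e_{HK}(R)-1\sim(2/3)^d$ as $d\to\infty$, whereas $m_d=O((2/\pi)^d)$. So the base $2/3$ is optimal.
\end{proof}

\subsection{Break points and smoothness}

\begin{proof}[Proof of Theorem (C)]
The first sentence of (1) is clear from Theorem~(A), since $H_p$ has compact support. In the exceptional case $\rho=0$, so \eqref{nu} and \eqref{nurec} show that $f_p$ is a $C^{n-1}$ spline with finitely many pieces. We now exclude this case.

We have $\rho=p^{-\alpha}$. By \eqref{rho}, $\alpha>1$ and $c/p>m_{n-1}p^{n-2}$. The last quantity is $p/2$ for $n=3$ and $p^2/3$ for $n=4$. By Lemma~\ref{taylor} it grows when $n$ is replaced by $n+2$. So $c>p$, that is, $\alpha<n-1$.

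For $0\le\beta<\alpha$, the $r$-th term of \eqref{nurec} has $C^\beta$ norm $O(p^{r(\beta-\alpha)})$. Hence $f_p\in C^\beta$.

Let $\Xi$ be the set of positive numbers among $\frac n2-1,\frac n2-2,\dots$. By \eqref{bs} and Theorem~(A), for $y>0$ we have
\begin{equation}\label{knots}
g_p(y)=\frac2{n!}\sum_{r\geq1}c^{r-1}\sum_{\xi\in\Xi}J_\xi\,(\xi p^{-r}-y)_+^n
\end{equation}
with integers $J_\xi$. Here $J_{n/2-1}=\eta_{3/2}$ and, if $n\geq5$, $J_{n/2-2}=\eta_{5/2}-d\eta_{3/2}$. Put $J_\xi=0$ for $\xi\notin\Xi$.

We saw in Section~5 that $\eta_{3/2}=4p^nL_p(\cos^2a)>0$. The identity $D_{5/2}-1=4\cos^2a\,(1-4\sin^2a)$ gives $\eta_{5/2}=\eta_{3/2}-4\eta'_{3/2}$, where $\eta'_{3/2}$ is the corresponding number for $n-2$. Hence $J_{n/2-2}<0$ for $n\geq5$.

For large $r$, the total coefficient of $(\xi p^{-r}-y)_+^n$ in \eqref{knots} is $\frac2{n!}c^{r-1}\Sigma_\xi$, where
$$\Sigma_\xi=\sum_{i\in\Z}c^iJ_{p^i\xi}.$$

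\smallskip
\noindent{\bf Claim}.\quad If $(p,n)\neq(2,6)$, then $\Sigma_\xi\neq0$ for some $\xi\in\Xi$.
\smallskip

Let $\Gamma=\frac n2+\Z$, so that $p\Gamma\subset\Gamma$. If $\xi=\frac n2-1$ is not in $p\Gamma$, then $\Sigma_\xi=J_\xi\neq0$. Otherwise $n\geq5$, and $\xi=\frac n2-2$ is not in $p\Gamma$. Again $\Sigma_\xi=J_\xi\neq0$, unless $p\xi\leq\xi+1$. That leaves $(p,n)=(3,5)$ and $(2,6)$. For $(3,5)$ one has $c=21$, $\eta_{3/2}=64$ and $\eta_{5/2}=0$, so $\Sigma_{1/2}=(21-6)\cdot64\neq0$. This proves the claim.

For such a $\xi$, the point $x_*+\xi p^{-r}$ is a break point of $f_p$ for all large $r$. Choose a compact interval $I\subset(0,\infty)$ around $\xi$ that contains no other point of $\bigcup_ip^i\Xi$. For large $r$ and $y\in I$,
$$f_p(x_*+p^{-r}y)=(\text{a polynomial of degree}\leq n)+\frac{2\Sigma_\xi}{c\,n!}\,p^{-r\alpha}(\xi-y)_+^n.$$
So on $x_*+p^{-r}I$ the uniform distance from $f_p$ to the polynomials of degree at most $n$ is a positive constant times $p^{-r\alpha}$. If $f_p$ were in $C^\beta$ with $\alpha<\beta\leq n$, Taylor's theorem would make this distance $O(p^{-r\beta})$, which is impossible.

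Finally let $(p,n)=(2,6)$. Then $c=8$, $\alpha=3$, $J_2=16$ and $J_1=-128$. The sum \eqref{knots} telescopes to $g_2(y)=\frac2{45}(1-|y|)_+^6$, so there are finitely many pieces. For $|y|\leq1$ we get
$$360\,\nu(y)=(3-|y|)^6-8(2-|y|)^6+13(1-|y|)^6.$$
The coefficient of $|y|^3$ is nonzero, so $f_2\notin C^3$.
\end{proof}

\section{A lower bound for singular local rings}

For a local ring $A$ put $\ell_{j,q}(A)=\ell(A/(\m^j+\m^{[q]}))$. This number does not change under a flat local extension whose closed fibre is a field. The first lemma is the argument of [ES] and [MT].

\begin{lemma}\label{hyp}
Let $A$ be the quotient of a regular local ring of dimension $d+1$ and characteristic $p$ by a nonzero element $G$ of the square of the maximal ideal. Then $\ell_{j,q}(A)\geq\ell_{j,q}(R)$.
\end{lemma}

\begin{proof}
We may assume that $A=\Bbbk[[x_0,\dots,x_d]]/(G)$ with $\Bbbk$ algebraically closed. Then $\ell_{j,q}(A)$ is the corank of multiplication by $G$ on a finite dimensional space. So it does not increase when $G$ is replaced by $G+\lambda Q$ for general $\lambda\in\Bbbk$.

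After a linear change of coordinates, the quadratic part of $G+\lambda Q$ is \eqref{nf}. Successive substitutions remove all higher terms that involve a variable from one of the hyperbolic pairs. For odd $n$ there remains a term $x_0^2$ times a unit. We divide the equation by this unit, and absorb its inverse in one variable of each pair. The resulting ring is the completion of $R$.
\end{proof}

To reduce to this case we glue two copies of $A$, and deform the result to a scheme with two hypersurface singularities.

\begin{prop}\label{dom}
Let $A$ be a complete local domain of dimension $d$ and characteristic $p$, with algebraically closed residue field $\Bbbk$ and multiplicity $e(A)\geq2$. Then $\ell_{j,q}(A)\geq\ell_{j,q}(R)$ for all $j$ and $q$.
\end{prop}

\begin{proof}
\underline{Step 1: two points with the same projection.} Let $\m=(y_1,\dots,y_r)$, and let $K$ be the fraction field of $A$. Since $A=A^p[y_1,\dots,y_r]$ and $[K:K^p]=p^d$, the $dy_i$ span the $d$-dimensional space $\Omega_{K/\Bbbk}$.

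Choose general $\Bbbk$-linear combinations $x_1,\dots,x_d$ of the $y_i$. They generate a reduction of $\m$. Moreover, for each of the finitely many Rees valuation rings $V$ of $\m$, the $dx_l$ form a basis of the lattice $\sum_iV\,dy_i$. Thus $dy_i=\sum_ly_{il}\,dx_l$, where the $y_{il}$ lie in every such $V$.

Let $A_0=\Bbbk[[x_1,\dots,x_d]]$, with fraction field $K_0$. The extension $K/K_0$ has degree $e(A)\geq2$. It is separable, because $\Omega_{K/K_0}=0$. Extend the order valuation of $A_0$ to a Galois closure of $K/K_0$. Let $O$ be the completed valuation ring, with uniformizer $\varpi$ and fraction field $E$. Choose distinct $K_0$-embeddings $\sigma_1,\sigma_2\colon K\to E$.

Each valuation ring $\sigma_\iota^{-1}(O)$ extends the order valuation of $A_0$. It is therefore a localization of the normalization of $A[x_2/x_1,\dots,x_d/x_1]$ at a height one prime containing $x_1$. So it is a Rees valuation ring of $(x_1,\dots,x_d)A$, and hence of $\m$ (see [SH, Chapter~10]). Consequently $\sigma_\iota(\m)\subset\varpi O$ and $\sigma_\iota(y_{il})\in O$.

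\smallskip
\underline{Step 2: functions vanishing to second order.} Let $\mathcal A=A\otimes_{A_0}O[[x_1,\dots,x_d]]$. Extend $\sigma_\iota$ to a continuous $O$-algebra map $\mathcal A\to O$, and call its kernel $\fp_\iota$. The elements $X_l=x_l-\sigma_1(x_l)$ lie in $\fp_1\cap\fp_2$.

Since $\fp_\iota\cap A=0$ and $K/K_0$ is separable, $\mathcal A_{\fp_\iota}$ is essentially \'etale over $O[[x]]_{(X_1,\dots,X_d)}$. So it is regular of dimension $d$. The map $g\mapsto g-\sigma_\iota(g)$ is a $\Bbbk$-derivation from $K$ to the cotangent space of this ring.

Number the $y_i$ so that $\delta=\sigma_2(y_1)-\sigma_1(y_1)$ divides all the $\sigma_2(y_i)-\sigma_1(y_i)$ in $O$. Then $0\neq\delta\in\varpi O$. Put
$$u=y_1-\sigma_1(y_1)-\sum_l\sigma_1(y_{1l})X_l,\qquad v=-y_1+\sigma_2(y_1)+\sum_l\sigma_2(y_{1l})X_l.$$
Then $u\in\fp_1^2\mathcal A_{\fp_1}$ and $v\in\fp_2^2\mathcal A_{\fp_2}$, while $\sigma_2(u)=\sigma_1(v)=\delta$. Hence the elements
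$$w=u+v-\delta,\qquad y_i'=y_i-\sigma_1(y_i)-\frac{\sigma_2(y_i)-\sigma_1(y_i)}\delta\,u$$
of $\mathcal A$ lie in $\fp_1\cap\fp_2$.

\smallskip
\underline{Step 3: semicontinuity.} Consider
$$\mathcal C=\mathcal A[Z]/(Z^2-wZ+uv),\qquad \mathfrak J=(y_1',\dots,y_r',w,Z),\qquad \mathcal T=\mathcal C/(\mathfrak J^j+\mathfrak J^{[q]}).$$
The ring $A'=\mathcal A/\varpi\mathcal A$ is a flat local extension of $A$ whose closed fibre is a field. We have $\mathcal C/\varpi\mathcal C=A'[Z]/((Z-u)(Z-v))$, so there is an exact sequence
$$A'[Z]/(Z-v)\longrightarrow\mathcal C/\varpi\mathcal C\longrightarrow A'[Z]/(Z-u)\longrightarrow0.$$
The outer terms are copies of $A'$. In each of them $\mathfrak J$ generates the maximal ideal, since its image contains $u$ and $v$, and hence all the $y_i$. Therefore
$$\ell(\mathcal T/\varpi\mathcal T)\leq2\,\ell_{j,q}(A).$$
By completeness $\mathcal T$ is a finite $O$-module, so $\dim_E(\mathcal T\otimes_OE)\leq2\,\ell_{j,q}(A)$.

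On the other hand, $\mathfrak J$ lies in the two distinct primes $(\fp_\iota,Z)$, and neither contains $\varpi$. At each of them the equation $Z^2-wZ+uv$ lies in the square of the maximal ideal of a regular local ring of dimension $d+1$. By Lemma~\ref{hyp}, each of the two localizations of $\mathcal T\otimes_OE$ has length at least $\ell_{j,q}(R)$. Thus $2\,\ell_{j,q}(R)\leq2\,\ell_{j,q}(A)$.
\end{proof}

\begin{proof}[Proof of Theorem (D)]
By Nagata's theorem [N, (40.6)], a formally unmixed local ring of multiplicity one is regular. So $e(A)\geq2$. We use only this condition, so we may assume that $A$ is complete with algebraically closed residue field.

Taylor's associativity formula [Ta] says that $h_A=\sum_\fp\ell(A_\fp)\,h_{A/\fp}$, where $\fp$ runs over the primes with $\dim A/\fp=d$. If some $A/\fp$ has multiplicity at least two, then $h_A\geq h_R$ by Proposition~\ref{dom}.

Otherwise all the $A/\fp$ are regular, and $\sum\ell(A_\fp)=e(A)\geq2$. Then $h_A$ is at least the $h$-function of $\Bbbk[[x_0,\dots,x_d]]/(x_0^2)$, which is at least $h_R$ by Lemma~\ref{hyp}.

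Finally, $h_R(s)=\int_0^sf_p$ by Theorem~\ref{unif}, and $f_p\geq f_\infty$ by Theorem~(B).
\end{proof}

\begin{rmk}\label{ver}
The proof that $h_A\geq h_R$ is valid for every $d\geq1$. The inequality cannot be strengthened to $f_A\geq f_p$ for graded $A$. Indeed, the second Veronese subring of $\Bbbk[x_1,\dots,x_d]$ has density function supported in $[0,\frac{d+1}2]$. For $n\geq3$ we have $\frac{d+1}2<n$, while $f_p(x)\geq f_\infty(x)=2(n-x)^n/n!>0$ for $x$ slightly less than $n$.
\end{rmk}

\section{The HK density function for $R_{p,4}$}

Let $n=3$, so that $x_*=\frac52$. Formula \eqref{finf} reads
$$f_\infty(x)=\begin{cases}\frac13x_+^3-\frac53(x-1)_+^3+\frac{11}3(x-2)_+^3&\text{if }x\leq\frac52,\\[2pt]\frac13(3-x)_+^3&\text{if }x\geq\frac52.\end{cases}$$
For odd $p$, Lemma~\ref{res} gives $c=(p^2+1)/2$ and $\eta_{3/2}=2(p^2-1)$. Hence
$$f_p(x)=f_\infty(x)+\frac{2(p^2-1)}3\sum_{r\geq1}\Bigl(\frac{p^2+1}2\Bigr)^{r-1}\Bigl(\frac1{2p^r}-\Bigl|x-\frac52\Bigr|\Bigr)_+^3 .$$
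For $p=2$ we get $f_2(x)=f_\infty(x)+\frac16(1-|2x-5|)_+^3$. Integration returns the known values
$$e_{HK}(R_{p,4})=\frac{29}{24}+\frac1{24(2p^2+1)}=\frac{29p^2+15}{24p^2+12}\quad(p\text{ odd}),\qquad e_{HK}(R_{2,4})=\frac54 .$$

For $p\geq5$ a series of this shape is obtained in [T2, Section~9], where it is remarked that $f_p\in C^2(\R)$. This holds away from $\frac52$, but fails at that point. For $x\neq\frac52$ the second derivative of $f_p-f_\infty$ is
$$4(p^2-1)\sum_{r\geq1}c^{r-1}\Bigl(\frac1{2p^r}-\Bigl|x-\frac52\Bigr|\Bigr)_+,$$
which tends to infinity as $x\to\frac52$, because $c>p$. The H\"older exponent given by Theorem~(C) is $1+\log_p\frac{2p^2}{p^2+1}$, which lies strictly between $1$ and $2$.

\end{document}
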